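\documentclass{amsart}
\usepackage{amsmath,amsthm,amssymb}
\usepackage{parskip}
\usepackage[colorlinks=true]{hyperref}
\numberwithin{equation}{section}
\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}

\newcommand{\R}{\mathbb{R}}
\newcommand{\T}{\mathbb{T}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\cH}{\mathcal{H}}
\newcommand{\cD}{\mathcal{D}}
\newcommand{\cK}{\mathcal{K}}
\newcommand{\sA}{\mathsf{A}}
\newcommand{\sC}{\mathsf{C}}
\newcommand{\sD}{\mathsf{D}}
\newcommand{\sE}{\mathsf{E}}
\newcommand{\sF}{\mathsf{F}}
\newcommand{\sW}{\mathsf{W}}
\newcommand{\sm}{\mathsf{m}}
\newcommand{\scc}{\mathsf{c}}
\newcommand{\dd}{\,\mathrm{d}}

\title[Loss of energy for the Boltzmann equation]{Loss of kinetic energy for an inhomogeneous Boltzmann equation}
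\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We construct a solution of the spatially inhomogeneous Boltzmann equation with elastic collisions that loses an arbitrarily large fraction of its kinetic energy in finite time. It is a distributional and renormalised solution, satisfies the entropy inequality and the local conservation laws for mass and momentum, and is a limit of energy-conserving solutions of fuzzy Boltzmann equations. The collision kernel is smooth and microreversible, with a bounded and rapidly decaying total rate, but it is not isotropic.
\end{abstract}
\maketitle

\section{Introduction}

This paper concerns the conservation of kinetic energy for large solutions of the spatially inhomogeneous Boltzmann equation. Free transport conserves energy, and so does every single collision. In the GENERIC description of the equation \cite{Ott05}, conservation of energy and production of entropy are both built into the structure of the evolution.

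Erbar and He \cite{EH24} made this structure rigorous for a \emph{fuzzy} Boltzmann equation, in which particles collide at a distance, as a step towards the classical equation. In \cite{EH25} they showed that fuzzy solutions converge to renormalised solutions when the range of the collisions tends to zero. One would like to know whether conservation of energy survives this limit. This is an instance of a problem that goes back to the work of DiPerna and Lions \cite{DL89}. Their solutions are only known to satisfy an energy inequality. To our knowledge, no example of a strict inequality has been given for any time-independent microreversible kernel.

We give such an example. The kernel is designed for the purpose, and the problem remains open for hard spheres and other isotropic kernels. Below we first recall the two equations and what is known about their energy. We then state the result and outline its proof.

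\subsection{The classical and the fuzzy Boltzmann equation}

For a density $f_t(x,v)$ on $\T^3\times\R^3$, where $\T=\R/\mathbb Z$, the Boltzmann equation reads
\begin{equation}\label{BE}
\partial_tf+v\cdot\nabla_xf=Q(f)\;,\qquad Q(f)=\int_{\R^3\times S^2}\big(f'f_*'-ff_*\big)B(v-v_*,\sigma)\dd v_*\dd\sigma\;.
\end{equation}
Here $f_*,f',f_*'$ are the values of $f$ at the velocities $v_*$ and
\begin{equation}\label{eq:pre-post}
v'=\frac{v+v_*}2+\frac{|v-v_*|}2\sigma\;,\qquad v_*'=\frac{v+v_*}2-\frac{|v-v_*|}2\sigma\;.
\end{equation}
We write $Q=Q^+-Q^-$ for the splitting into gain and loss terms. The kernel $B\ge0$ is symmetric in the two particles and microreversible:
\begin{equation}\label{eq:sym}
B(z,\sigma)=B(-z,-\sigma)=B\big(|z|\sigma,z/|z|\big)\;.
\end{equation}
We call $\bar B(z)=\int_{S^2}B(z,\sigma)\dd\sigma$ the \emph{total rate}. By \eqref{eq:sym}, the energy $\sE$ is formally conserved and the entropy $\cH$ formally decreases at the rate $\cD$, where
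\begin{gather*}
\sE(f)=\frac12\int|v|^2f\;,\qquad \cH(f)=\int f\log f\;,\\
\cD(f)=\frac14\int\big(f'f_*'-ff_*\big)\log\frac{f'f_*'}{ff_*}\,B\dd x\dd v\dd v_*\dd\sigma\;.
\end{gather*}

Let $\kappa$ be a bounded, even probability density on $\T^3$. The fuzzy Boltzmann equation is
\begin{equation}\label{FBE}
\partial_tf+v\cdot\nabla_xf=Q_\kappa(f)\;,
\end{equation}
with
\[
Q_\kappa(f)=\int\big(f(x,v')f(x_*,v_*')-f(x,v)f(x_*,v_*)\big)B\,\kappa(x-x_*)\dd x_*\dd v_*\dd\sigma\;.
\]
If $\bar B$ is bounded, then $Q_\kappa$ is a bounded quadratic map on $L^1$, also with the weight $1+|v|^2$. Hence \eqref{FBE} is well posed and conserves energy.

\subsection{Conservation of energy}

The renormalised solutions of \cite{DL89,DL91} conserve mass and total momentum, and satisfy the entropy inequality and $\sE(f_t)\le\sE(f_0)$. The energy that may escape to infinite velocities in their construction appears as a defect measure in the local momentum balance \cite{LM01}. We refer to \cite{Vil02} for a discussion of these problems. For solutions depending on one space variable, conservation of energy is known for certain classes of isotropic kernels, see \cite{Cer95,BCP06}. Recent preprints show non-uniqueness for hard spheres among solutions that do conserve energy \cite{OAI26}, and study blow-up for very hard potentials \cite{JSWZZ26}.

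In the spatially homogeneous case with cutoff hard potentials, the energy of a weak solution cannot decrease \cite{MW99,Lu99}. It can increase \cite{LW02}, and such solutions play a role in the large deviations of Kac's particle system \cite{Hey23}. They violate the energy inequality, so they are not limits of energy-conserving approximations with the same datum.

The closest precedent for our mechanism is due to Basile, Benedetto, Bertini and Caglioti \cite{BBBC21}. In a homogeneous model with discrete energies, they let two particles of equal energy pass all of it to one of them, so that the energy evaporates in finite time. Their path is a large deviation. It solves a modified equation whose kernel is irreversible and depends on time. In our setting, both the irreversibility and the increasing collision rates have to be produced by the solution itself.

\subsection{Loss of energy in the local limit}

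Our main result is the following (see Theorems \ref{thm:exist} and \ref{thm:loss} below).

\begin{theorem}\label{thm:main}
Let $\varepsilon\in(0,1)$ and $T>1$. There exist
\begin{itemize}
\item a kernel $0\le B\in C^\infty(\R^3\times S^2)$ satisfying \eqref{eq:sym}, whose total rate $\bar B$ is bounded by $1$ and decays faster than any power of $|z|$, and
\item a probability density $f_0$ on $\T^3\times\R^3$ with compact support and finite entropy,
\end{itemize}
with the following property. Let $\kappa_n$ be any sequence of bounded, even probability densities converging weakly to $\delta_0$. Let $f^n$ be the corresponding solutions of \eqref{FBE} with datum $f_0$, which conserve energy. Then $(f^n)$ is weakly relatively compact in $L^1([0,T]\times\T^3\times\R^3)$, and every limit point $f$ satisfies:
\begin{itemize}
\item[(i)] $f\in C([0,T];L^1)$ is a distributional and renormalised solution of \eqref{BE} with datum $f_0$. We have $|v|^qQ^\pm(f)\in L^1([0,T]\times\T^3\times\R^3)$ for all $q\in[0,2)$, and the local conservation laws for mass and momentum hold without defect.
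\item[(ii)] $\cH(f_t)+\int_0^t\cD(f_s)\dd s\le\cH(f_0)$ for all $t\in[0,T]$.
\item[(iii)] The energy drops at time $1$:
\[
\sE(f_t)=\sE(f_0)\quad\text{for }0\le t<1\;,\qquad \sE(f_t)=\sE(f_1)\le\varepsilon\,\sE(f_0)\quad\text{for }1\le t\le T\;.
\]
\end{itemize}
\end{theorem}

The range of $q$ in (i) is sharp, since integrability for $q=2$ implies conservation of energy. Along a solution, the two dissipation potentials of \cite{EH24} add up to $\cD$. Thus (ii) says that the local version of their functional $\mathcal L_T$ is non-positive on $f$. For local collisions, this variational inequality therefore does not imply conservation of energy.

The kernel is not isotropic. It also concentrates on ever smaller sets of angles as $|z|\to\infty$, so only $\bar B$, and not $B$ itself, is bounded. It meets the integrability and growth hypotheses of \cite{DL89}, but neither their isotropy hypothesis nor the pointwise bounds of \cite{EH24}. We therefore prove existence and convergence directly. The theorem shows that a proof of energy conservation for physical kernels would have to use more than the symmetries \eqref{eq:sym}, bounds on the total rate, the entropy inequality and the fuzzy approximation.

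We now describe the construction. The solution depends only on $x_1$. At stage $k$ the energy is carried by four beams of total mass $2^{-k}$ and speed $2^{k/2}$. They run inside a very thin layer of slow gas, which we call a \emph{wall}. The layer is so thin that the beams collide quickly, although their mass and the total rate are tiny. When two perpendicular particles collide, one of them takes almost all the energy. Both leave the layer, which suppresses the reverse collision. The fast particles then cross the next, much thinner wall. There they exchange their normal velocity with wall particles and are trapped, and stage $k+1$ begins. Stage $k$ ends at about the time $1-1/k$. The idea of designing a nonlinearity that runs such a cascade is in the spirit of Tao's work on an averaged Navier--Stokes equation \cite{Tao16}.

The main difficulty is that a smooth, reversible kernel also allows unintended collisions. Those of the first stage already involve more mass than a late stage possesses. We control them by counting. A transversality estimate of the type introduced by Tartar \cite{Tar80}, see also \cite{Bon87}, bounds the number of collisions by the number of particles ever produced at each velocity. We then show that every unintended collision either is rare or has a rare collision among its last few ancestors.

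\subsection*{Organisation}
Section \ref{sec:prelim} introduces the kernel and the datum. In Section \ref{sec:solv} we count collisions and pass to the limit in \eqref{FBE}. Section \ref{sec:loss} follows the cascade and completes the proof of Theorem \ref{thm:main}. The appendix treats the fuzzy equation for our kernel.

\section{Preliminaries}\label{sec:prelim}

We fix $T>1$. The construction starts at a large integer $k_0$. Constants $C$, and those in $O(\cdot)$, may depend on $T$ but never on $k_0$. All statements are meant for $k_0$ sufficiently large.

Our densities depend on $x$ only through $y=x_1\in\T$. We write $v=(u,p)\in\R\times\C$, where $u=v_1$ is the \emph{normal velocity}. A \emph{collision} is a point $(v,v_*,\sigma)$ of $\Omega=\R^6\times S^2$. Its \emph{inputs} are $v,v_*$ and its \emph{outputs} are $v',v_*'$. We put
\[
z=v-v_*=(\xi,\zeta)\;,\qquad z'=v'-v_*'=|z|\sigma=(\xi',\zeta')\;,\qquad\varphi=\arg(\zeta'/\zeta)\in(-\pi,\pi]\;.
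\]
For fixed $z$ we have $\dd\sigma=|z|^{-1}\dd\xi'\dd\varphi$.

\subsection{Scales}

We set
\[
V_k=2^{k/2}\;,\qquad U_k=2^{-k^2}\;,\qquad a_k=2^{-k^3}\;,\qquad \eta_k=2^{-k^4}\;,\qquad\Delta_k=U_k-U_{k+1}\;.
\]
These are the speed of the beams, the velocity of the wall, the normal speed at which particles leave it, its thickness, and the relative speed of consecutive walls. We will often use that $a_j/U_k$ and $\eta_j/a_k$ are smaller than any fixed power of $2^{-k}$ when $j\ge k/C$. Since $U_{k+1}/U_k\to0$, we also have
\begin{gather}
m\ne n\;,\quad |u-U_m|\le U_m/8\;,\quad|u_*-U_n|\le U_n/8\quad\Longrightarrow\quad|u-u_*|\ge U_n/2\;,\label{eq:sep}\\
\big||U_m-U_n|-\Delta_r\big|\le U_{r+1}/2\quad\Longrightarrow\quad\{m,n\}=\{r,r+1\}\;.\label{eq:sidon}
\end{gather}
For \eqref{eq:sidon}, the size of $|U_m-U_n|$ determines the smaller index, and the remainder determines the larger one.

Let $P_k(R)\subset\C$ be the union of the four closed discs of radius $R$ centred at $i^n(1+i)^k$, $n=0,1,2,3$. The centres have modulus $V_k$. Define $R_{k_0}=1$ and $R_{k+1}=\sqrt2R_k+7$. Then $R_k\le\delta V_k$, where $\delta=18/V_{k_0}$ is small. For $k\ge k_0$ we consider the sets of velocities
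\begin{align*}
\sF_k&=\big\{|u-U_k|\le\eta_k\;,\ |p|\le1\big\}\;,\\
\sA_k&=\big\{|u-U_k|\le2\eta_k\;,\ p\in P_k(R_k)\big\}\;,\\
\sC_k&=\big\{2a_k\le|u-U_k|\le4a_k\;,\ p\in P_{k+1}(R_{k+1}-6)\big\}\;,\\
\sD_k&=\big\{a_k\le|u-U_k|\le5a_k\;,\ |p|\le3R_k\big\}\;.
\end{align*}
All these sets are pairwise disjoint. They describe the wall, the beams, the fast products and the debris of stage $k$.

\subsection{The collision kernel}

Let $\vartheta\le1$ be a smooth, even probability density supported in $[-1,1]$, and let $\vartheta_s=s^{-1}\vartheta(\cdot/s)$. We choose smooth cut-off functions with values in $[0,1]$ as follows.
\begin{itemize}
\item $\chi$ equals $1$ on $[0.99,1.01]$ and is supported in $[0.98,1.02]$.
\item $\psi_k(\xi)$ is even, equals $1$ for $2k^{-5}\eta_k\le|\xi|\le4\eta_k$, and is supported in
\begin{equation}\label{eq:supp-psi}
k^{-5}\eta_k\le|\xi|\le5\eta_k\;.
\end{equation}
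\item $w_k(\xi,\zeta)$ is even in $\xi$ and invariant under $\zeta\mapsto i\zeta$. It equals $1$ if $a_k\le\big||\xi|-\Delta_k\big|\le5a_k$ and $\zeta\in P_{k+1}(R_{k+1}-4)$, and it is supported in
\begin{equation}\label{eq:supp-w}
a_k/2\le\big||\xi|-\Delta_k\big|\le6a_k\;,\qquad\zeta\in P_{k+1}(R_{k+1}-2)\;.
\end{equation}
\end{itemize}
With the rates $\alpha_k=k^52^k\eta_k$ and $\beta_k=k^7U_k$ we define, as functions of $(z,z')$,
\begin{align*}
B_k^{\rm mer}(z,z')&=\tfrac14\alpha_k|z|\,\chi\big(|z|/V_{k+1}\big)\,\psi_k(\xi)\,\vartheta_{a_k}\big(|\xi'|-6a_k\big)\,\vartheta_{a_k}\big(|\varphi|-\pi/2\big)\;,\\
B_k^{\rm spl}(z,z')&=B_k^{\rm mer}(z',z)\;,\\
B_k^{\rm ex}(z,z')&=\beta_k|z|\,w_k(z)\,w_k(z')\,\vartheta_{\eta_{k+1}}(\xi+\xi')\,\vartheta_{a_k}(\varphi)\;,
\end{align*}
and
\begin{equation}\label{eq:B}
B=\sum_{k\ge k_0}\big(B_k^{\rm mer}+B_k^{\rm spl}+B_k^{\rm ex}\big)\;.
\end{equation}
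The summands have disjoint supports. A collision in one of these supports is called a \emph{merger}, a \emph{splitting} or an \emph{exchange} of \emph{index} $k$, respectively. A collision of index $k$ satisfies
\begin{equation}\label{eq:index}
0.98\,V_{k+1}\le|z|\le1.02\,V_{k+1}\;,\qquad0<|\xi|\le U_k\le 1/T\;.
\end{equation}

The sum \eqref{eq:B} is locally finite, so $B$ is smooth. It is invariant under $(z,z')\mapsto(-z,-z')$ and $(z,z')\mapsto(z',z)$, which is \eqref{eq:sym}. It is also invariant when $\zeta$ and $\zeta'$ are both multiplied by $i$.

Recall that $|\xi|$ is at least $k^{-5}\eta_k$, $5a_k$ and $U_k/2$ on the three supports. Integrating in $\varphi$, and then in $\xi'$, we obtain the following upper bounds:
\begin{equation}\label{eq:table}
\renewcommand{\arraystretch}{1.4}
\begin{array}{c|ccc}
\bullet&\text{merger}&\text{splitting}&\text{exchange}\\\hline
|\xi|^{-1}\int B_k^\bullet\dd\sigma&k^{10}2^k&\eta_k&2k^7\\
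|\xi|^{-1}|z|^{-1}\int B_k^\bullet\dd\varphi&k^{10}2^k/a_k&1&2k^7/\eta_{k+1}
\end{array}
\end{equation}
In particular $\bar B\le2k^{10}2^kU_k$ on the shell \eqref{eq:index}. So $\bar B\le1$, and $\bar B$ decays faster than any power.

In an exchange of index $k$ we have $|\zeta'-\zeta|\le1$, and hence
\begin{equation}\label{eq:exchange}
|u'-u_*|=|u_*'-u|\le\eta_{k+1}\;,\qquad|p'-p|=|p_*'-p_*|\le1\;.
\end{equation}
In a merger of index $k$ we have
\begin{equation}\label{eq:merger}
5a_k\le|\xi'|\le7a_k\;,\qquad\min_\pm|\zeta'\pm i\zeta|\le1\;.
\end{equation}

\begin{definition}
A \emph{regular merger} of index $k$ is a merger of index $k$ with both inputs in $\sA_k$. A \emph{regular capture} of index $k$ is an exchange of index $k$ with one input in $\sC_k$ and the other in $\sF_{k+1}$. All other collisions are \emph{irregular}.
\end{definition}

\begin{lemma}\label{lem:regular}
\begin{itemize}
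\item[(i)] A regular merger of index $k$ has one output in $\sC_k$ and one in $\sD_k$. If $v,v_*\in\sA_k$ belong to adjacent discs and $|u-u_*|\ge2k^{-5}\eta_k$, then $\bar B(v-v_*)=\alpha_k$.
\item[(ii)] A regular capture of index $k$ has one output in $\sA_{k+1}$ and one in $\sD_k$. If $v\in\sC_k$ and $v_*\in\sF_{k+1}$, then $\bar B(v-v_*)=\beta_k$.
\end{itemize}
\end{lemma}

\begin{proof}
(i) By \eqref{eq:index} the inputs lie in adjacent discs. By symmetry we may assume that $p$ and $p_*$ are within $R_k$ of $(1+i)^k$ and $i(1+i)^k$, respectively. By \eqref{eq:merger}, the $p$-components of the outputs are within distance $1$ of
\[
\tfrac{1+i}2\,p+\tfrac{1-i}2\,p_*\qquad\text{and}\qquad\tfrac{1-i}2\,p+\tfrac{1+i}2\,p_*\;.
\]
These points are within $\sqrt2R_k=R_{k+1}-7$ of $(1+i)^{k+1}$ and of $0$. The normal velocities are $(u+u_*\pm\xi')/2$, and their distance from $U_k$ lies in $[2a_k,4a_k]$. For the rate, note that both cut-off functions in $B_k^{\rm mer}$ equal $1$.

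(ii) The first claim follows from \eqref{eq:exchange}. For the second, note that $w_k(z)=w_k(z')=1$ wherever the last two factors of $B_k^{\rm ex}$ are non-zero.
\end{proof}

\subsection{The initial datum}

Let $t_k=1-1/k$. The wall $k$ moves along the line $y_k(t)=y_k(0)+U_kt$, where $y_{k_0}(0)=0$ and $y_{k+1}(t_k)=y_k(t_k)$. We set
\begin{equation}\label{eq:datum}
f_0=G^0+\sum_{k\ge k_0}F_k^0\;.
\end{equation}
Here $F_k^0$ is the uniform density of mass $k^{-6}$ on $\{|y-y_k(0)|\le\eta_k\}\times\sF_k$, and $G^0$ is the uniform density of mass $2^{-k_0}$ on $\{|y|\le\eta_{k_0}\}\times\sA_{k_0}$. The datum has compact support and is \emph{symmetric}, by which we mean invariant under $p\mapsto ip$. Its entropy is finite because $\int F_k^0|\log F_k^0|\le Ck^{-2}$. Moreover,
\begin{equation}\label{eq:E0}
\int f_0\le\frac12\;,\qquad\int|v|^2f_0=1+O(1/k_0)\;.
\end{equation}
We normalise the mass only at the very end.

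\section{Solvability and the local limit}\label{sec:solv}

In this section we show that almost all collisions at high energy are regular, uniformly in the fuzziness. This allows us to pass to the limit in \eqref{FBE}.

For densities depending only on $y$, the operator $Q_\kappa$ involves only the first marginal of $\kappa$. From now on $\kappa$ therefore denotes an even probability measure on $\T$. The choice $\kappa=\delta_0$ gives \eqref{BE}. We have $Q_\kappa^-(f)=\nu f$ with the collision frequency $\nu=\kappa*_y\bar B*_vf$.

\begin{definition}[Weak solution]
A \emph{weak solution} is a function $0\le f\in C([0,T];L^1(\T\times\R^3))$ with $Q_\kappa^\pm(f)\in L^1([0,T]\times\T\times\R^3)$ that takes the datum \eqref{eq:datum} and satisfies $(\partial_t+u\partial_y)f=Q_\kappa(f)$ in the sense of distributions.
\end{definition}

A weak solution is absolutely continuous along almost every characteristic. In particular it is a renormalised solution.

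\subsection{The collision measure}

Fix a weak solution $f$ and $t\in[0,T]$. Let $0\le g_0\le f_0$ and $0\le q\le Q_\kappa^+(f)$. Integrating along characteristics, we find a unique solution of
\[
(\partial_t+u\partial_y+\nu)g=q\;,\qquad g|_{t=0}=g_0\;,
\]
and it satisfies $0\le g\le f$. We call $g$ the \emph{part} of $f$ with datum $g_0$ and source $q$. Its \emph{birth density} up to time $t$ is
\[
N_g(v)=\int_\T g_0\dd y+\int_0^t\int_\T q\dd y\dd s\;.
\]
We write $N=N_f$, and $N(S)=\int_SN\dd v$ for $S\subset\R^3$.

\begin{lemma}\label{lem:trans}
Let $g,h$ be parts of $f$. For almost all $y,v,v_*$ with $T|u-u_*|\le1$ we have
\begin{align}
\int_0^t\int_\T\nu g_s(y,v)\dd y\dd s&\le N_g(v)\;,\label{eq:death}\\
\int_0^th_s(y+us,v_*)\dd s&\le\frac{N_h(v_*)}{|u-u_*|}\;,\label{eq:line}\\
\int_0^t\int_\T g_s(y,v)\,(\kappa*h_s)(y,v_*)\dd y\dd s&\le\frac{N_g(v)N_h(v_*)}{|u-u_*|}\;.\label{eq:bilinear}
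\end{align}
\end{lemma}

\begin{proof}
Integrating the equation for $g$ gives \eqref{eq:death}. Dropping the term $\nu g$ gives
\[
g_s(y+us,v)\le\Phi_g(y,v):=g_0(y,v)+\int_0^tq_\tau(y+u\tau,v)\dd\tau\;,\qquad\int_\T\Phi_g\dd y=N_g\;.
\]
Thus $h_s(y+us,v_*)\le\Phi_h(y+(u-u_*)s,v_*)$. The argument of $\Phi_h$ goes at most once around $\T$, which proves \eqref{eq:line}. For \eqref{eq:bilinear}, substitute $y+us$ for $y$, bound $g$ by $\Phi_g$ and apply \eqref{eq:line}.
\end{proof}

The collisions up to time $t$ are counted by the finite measure
\[
\dd\Gamma_t=\frac12B\Big(\int_0^t\int_\T f_s(y,v)\,(\kappa*f_s)(y,v_*)\dd y\dd s\Big)\dd v\dd v_*\dd\sigma
\]
on $\Omega$. It is symmetric in the two particles, and we often drop the index $t$. For bounded $\phi(v)$ we have, with $\overline\nabla\phi=\phi'+\phi_*'-\phi-\phi_*$,
\begin{equation}\label{eq:balance}
\int\phi N=\int\phi f_0+\int(\phi'+\phi_*')\dd\Gamma\;,\qquad\int\phi f_t=\int\phi f_0+\int\overline\nabla\phi\dd\Gamma\;.
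\end{equation}
By the first identity, each partition of $\Omega$ splits $N$ into the contribution of the datum and the births from each class of collisions. By \eqref{eq:bilinear},
\begin{equation}\label{eq:Gamma-N}
\dd\Gamma\le\frac B{2|\xi|}\,NN_*\dd v\dd v_*\dd\sigma\;.
\end{equation}

For $0\le N^\circ\le N$, put $\theta=N^\circ/N$. The collisions \emph{using} $N^\circ$ are counted by the measure $\Gamma[N^\circ]=(\theta+\theta_*)\Gamma$. If $N=N^\circ$ on a set $S$, this measure dominates the restriction of $\Gamma$ to the collisions with an input in $S$. By \eqref{eq:death},
\begin{equation}\label{eq:use}
\Gamma[N^\circ](\Omega)\le\int N^\circ\dd v\;.
\end{equation}
We measure the concentration of $N^\circ$ in the normal velocity by
\[
\|N^\circ\|_u=\operatorname*{ess\,sup}_u\int_\C N^\circ(u,p)\dd p\;.
\]

\begin{lemma}\label{lem:diffuse}
Assume that $N(\R^3)\le1$. The births from all mergers, splittings and exchanges of index $k$ have $\|\cdot\|_u$ at most
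\[
Ck^{10}2^k/a_k\;,\qquad C\;,\qquad Ck^7/\eta_{k+1}\;,
\]
respectively. Moreover, for $0\le N^\circ\le N$,
\begin{equation}\label{eq:use-diffuse}
\Gamma[N^\circ]\big(\text{mergers of index }j\big)\le Cj^{10}2^j\eta_j\|N^\circ\|_u\;.
\end{equation}
\end{lemma}

\begin{proof}
For fixed inputs, the normal velocities of the outputs are $(u+u_*\pm\xi')/2$. So the first claim follows from \eqref{eq:Gamma-N} and the second row of \eqref{eq:table}. For \eqref{eq:use-diffuse} we use the first row and the constraint $|u-u_*|\le5\eta_j$.
\end{proof}

\subsection{Irregular collisions are rare}

The \emph{level} of a collision is the integer $\ell$ with
\[
2^\ell\le|v|^2+|v_*|^2<2^{\ell+1}\;.
\]
Let $\Omega_\ell$ be the set of collisions of level $\ell$. By \eqref{eq:index}, a collision of index $j$ and level $\ell$ satisfies $j\le\ell+1$, so only levels $\ell\ge k_0-1$ occur. Moreover,
\begin{equation}\label{eq:dichotomy}
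\text{either}\quad|v|^2,|v_*|^2\ge2^{\ell-7}\qquad\text{or}\qquad j\ge\ell-1\;.
\end{equation}
Indeed, if the first alternative fails, then $|z|\ge0.9\cdot2^{\ell/2}$.

We denote by $\sm_k(t)$ and $\scc_k(t)$ the $\Gamma_t$-measure of the regular mergers and regular captures of index $k$. We also put $\scc_{k_0-1}(t)=2^{-k_0}$. The next result is the main estimate of the paper.

\begin{proposition}\label{prop:count}
Let $f$ be a weak solution and $t\in[0,T]$. Assume that
\begin{equation}\label{eq:boot}
\Gamma_t(\Omega_\ell)\le\ell\,2^{-\ell}\qquad\forall\ell\ge k_0-1\;.
\end{equation}
Then, for all $\ell\ge k_0-1$ and $k\ge k_0$,
\begin{gather}
\Gamma_t\big(\text{irregular collisions of level}\ge\ell\big)\le\ell^{-20}2^{-\ell}\;,\label{eq:irregular}\\
\sm_k(t),\ \scc_k(t)\le2^{-k}\;,\qquad\Gamma_t(\Omega_\ell)\le7\cdot2^{-\ell}\;.\label{eq:improved}
\end{gather}
\end{proposition}

\begin{proof}
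From \eqref{eq:boot} and the form of $f_0$ we get
\begin{equation}\label{eq:fast}
N(\R^3)\le1\;,\qquad N\big(\{|v|^2\ge2^{\ell-7}\}\big)\le C\ell2^{-\ell}\quad\forall\ell\ge k_0-1\;.
\end{equation}
Call a set $S\subset\Omega$ \emph{negligible} if
\[
\Gamma(S\cap\Omega_\ell)\le\ell^C2^{-\ell-\sqrt\ell}\qquad\forall\ell\ge k_0-1\;.
\]
A property holds for \emph{essentially all} collisions if it holds outside a negligible set. The exponent $C$ will be increased only a fixed number of times. To prove \eqref{eq:irregular}, it is therefore enough to show that essentially all collisions are regular. We do this in three steps, and count the regular collisions in a fourth.

\medskip
\textbf{Step 1: Collisions that can be discarded directly.}

Consider collisions of level $\ell$ and index $j<\ell/2$. By \eqref{eq:dichotomy}, both inputs lie in the set estimated in \eqref{eq:fast}. By \eqref{eq:Gamma-N} and \eqref{eq:table}, these collisions have measure at most $\ell^C2^{\ell/2}4^{-\ell}$, which is negligible. The splittings of index $j\ge\ell/2$ have measure at most $\eta_j$ and are negligible as well.

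To treat exchanges, let $N^{(\ell)}$ be $N$ without the contributions of the $F_n^0$ with $n>\ell^{2/3}$. We claim that for every interval $I$ of length at most $2^{-\ell^3/9}$,
\begin{equation}\label{eq:interval}
N^{(\ell)}\big(\{u\in I\}\big)\le C\ell2^{-\sqrt\ell}\;.
\end{equation}
By \eqref{eq:boot}, the total mass of the births from collisions of level at least $\sqrt\ell$ obeys this bound. So does the mass of $G^0$ if $k_0>\ell^{2/3}$. All remaining contributions come from collisions of index at most $\sqrt\ell+1$, or from pieces of the datum with index at most $\ell^{2/3}$. By Lemma \ref{lem:diffuse} and the form of $f_0$, their sum has $\|\cdot\|_u\le\ell^C2^{\ell^{8/3}}$. Multiplying by $|I|$ proves \eqref{eq:interval}.

Now consider an exchange of level $\ell$ and index $j\ge\ell/2$, and let $v$ be its faster input, so that $|v|^2\ge2^{\ell-1}$. Given $v$, condition \eqref{eq:supp-w} confines $u_*$ to two intervals of length $12a_j\le2^{-\ell^3/9}$. By \eqref{eq:Gamma-N}, \eqref{eq:table}, \eqref{eq:fast} and \eqref{eq:interval}, those exchanges for which $v_*\notin\bigcup_{n>\ell^{2/3}}\sF_n$ have measure at most $Cj^7\ell^22^{-\ell-\sqrt\ell}$. For the remaining ones we have $\ell\in\{j,j+1\}$.

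We call an exchange of index $r$ with an input in $\sF_n$, $n>r^{2/3}$, a \emph{capture of type} $(r,n)$. By \eqref{eq:supp-w} and \eqref{eq:exchange}, it has a slow output with $|p|\le2$ and a fast output with
\begin{equation}\label{eq:capture-out}
|u-U_n|\le\eta_n+\eta_{r+1}\;,\qquad p\in P_{r+1}(R_{r+1})\;.
\end{equation}
Let $\cK_0$ consist of all captures, and of all mergers whose index is at least half their level. We have shown that essentially all collisions belong to $\cK_0$.

\medskip
\textbf{Step 2: Tracing back the inputs.}

Let $\cK\subset\cK_0$ be a Borel set containing essentially all collisions. We claim the following.
\begin{itemize}
\item[(A)] For essentially all captures, of index $r$ say, the fast input is an output of a merger in $\cK$ whose index lies in $[r/3,3r]$.
\item[(B)] For essentially all mergers, of index $j$ say, each input satisfies one of the following: it lies in $\sF_n$ for some $n\ge j$; it lies in $\sA_{k_0}$ and $j=k_0$; or it is an output of a capture in $\cK$ whose index lies in $[j-1,5j]$.
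\end{itemize}

Fix a level $\ell$. Let $N^\circ$ consist of the births from collisions of level larger than $2\ell$, and from collisions outside $\cK$ of level at least $\ell-7$. Then $\int N^\circ\le\ell^C2^{-\ell-\sqrt\ell}$. By \eqref{eq:use} we may discard the collisions of level $\ell$ that use $N^\circ$.

Consider a capture of level $\ell$ and type $(r,n')$. Its fast input has speed close to $V_{r+1}$. Hence it is neither a velocity in the support of $f_0$ nor an output of a collision of level below $\ell-7$. So we may assume that it is an output of a collision in $\cK$ with level in $[\ell-7,2\ell]$. The index of that collision lies in $[r/3,3r]$.

Suppose that the earlier collision is a capture. Comparing speeds, we see that it has type $(r,n)$ for some $n$. By \eqref{eq:capture-out}, the later capture then satisfies
\[
\big||\xi|-|U_n-U_{n'}|\big|\le\eta_n+\eta_{n'}+\eta_{r+1}\;.
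\]
As $n,n'>r^{2/3}$, the right-hand side is much smaller than $U_{r+1}$. So \eqref{eq:supp-w} and \eqref{eq:sidon} give $\{n,n'\}=\{r,r+1\}$. But then $\big||\xi|-\Delta_r\big|\le3\eta_r$, contradicting \eqref{eq:supp-w}. This proves (A).

For (B), fix also the index $j\in[\ell/2,\ell+1]$. Let $N^{\circ\circ}$ consist of
\begin{itemize}
\item the births from mergers and splittings of index at most $2\ell+1$,
\item the births from exchanges of index at most $j-2$,
\item the contributions of the $F_n^0$ with $n<j$, and that of $G^0$ if $k_0<j$.
\end{itemize}
Lemma \ref{lem:diffuse} gives $\|N^{\circ\circ}\|_u\le\ell^C/\eta_{j-1}$. Since $\eta_j/\eta_{j-1}\le2^{-j^3}$, estimate \eqref{eq:use-diffuse} allows us to discard the mergers of level $\ell$ and index $j$ that use $N^{\circ\circ}$.

Apart from the pieces of the datum listed in (B), what remains of $N$ are births from exchanges of index $r\ge j-1$ and level at most $2\ell$. In particular $r\le5j$. If such an exchange produces an input of our merger, then its level is at least $\ell-7$. This is clear in the first case of \eqref{eq:dichotomy}. In the second case its level is at least $r-1\ge\ell-3$. Having discarded $N^\circ$, we may thus assume that the exchange belongs to $\cK$. This proves (B).

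\medskip
\textbf{Step 3: Iteration.}

We apply (B) and (A) alternately, three times each. Each time, $\cK$ is the set of collisions in $\cK_0$ having the properties obtained so far. Put $\sW_n=\{|u-U_n|\le2\eta_n\}$.

(1) Say that a merger of index $j$ is \emph{on the wall} $n$ if $n\ge(j-1)^{2/3}$ and both inputs satisfy $|u-U_n|\le2\eta_n+6\eta_j$. At least one input of a merger has $|p|>2$. So (B), \eqref{eq:capture-out} and \eqref{eq:supp-psi} show that essentially all mergers are on a wall.

(2) Consider a capture of type $(r,n')$ whose fast input $v$ is an output of a merger of index $j\in[r/3,3r]$ on the wall $n$. We claim that
\begin{equation}\label{eq:arith}
\{n,n'\}=\{r,r+1\}\;,\qquad j=r\;,\qquad2a_r\le|u-U_n|\le4a_r\;.
\end{equation}
By \eqref{eq:merger}, the number $|u-U_n|$ is within $2\eta_n+6\eta_j$ of the interval $[\frac52a_j,\frac72a_j]$. Since $n,n'\ge(r/4)^{2/3}$, all of $a_j,a_r,\eta_j,\eta_n,\eta_{n'}$ are much smaller than $U_{r+1}$. So the first assertion follows from \eqref{eq:supp-w} and \eqref{eq:sidon}. It implies that $\eta_n$ and $\eta_{n'}$ are much smaller than $a_j$. Hence both $|u-U_n|$ and $\big||\xi|-\Delta_r\big|$ lie in $[2a_j,4a_j]$, and \eqref{eq:supp-w} forces $j=r$.

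By (A), \eqref{eq:exchange} and \eqref{eq:capture-out}, essentially all captures of index $r$ therefore have their fast output in $\sW_r\cup\sW_{r+1}$, and a slow output with
\begin{equation}\label{eq:slow-out}
a_r\le|u-U_m|\le5a_r\qquad\text{for some }m\in\{r,r+1\}\;.
\end{equation}

(3) By (B), essentially all mergers of index $j$ have one input in $\sW_n$ for some $n\in[j-1,5j+1]$. The other input lies in some $\sW_m$, or satisfies \eqref{eq:slow-out} with $r\le5j$. Since $|\xi|\le5\eta_j$, we have $m=n$ by \eqref{eq:sep}. The case \eqref{eq:slow-out} is then impossible, because $a_r-2\eta_n>5\eta_j$. So both inputs lie in $\sW_n$. Now $j^{-5}\eta_j\le|\xi|\le4\eta_n$ gives $n\in\{j-1,j\}$.

(4) We apply (A) and \eqref{eq:arith} again, this time knowing that $n\le j$. It follows that $n=r$ and $n'=r+1$. By \eqref{eq:capture-out}, essentially all captures of index $r$ have their fast output in $\sA_{r+1}$.

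(5) By (3), essentially all mergers of index $j$ have both inputs in one set $\sW_n$ with $n\le j$. No velocity satisfying \eqref{eq:slow-out} lies in such a set. So (B) and (4) show that each input lies in $\sF_m\cup\sA_m$ for some $m\ge j$. Therefore $m=n=j$. By \eqref{eq:index}, neither input can lie in $\sF_j$. Thus essentially all mergers are regular.

(6) By (A) and \eqref{eq:arith}, essentially all captures of index $r$ have type $(r,r+1)$, and their fast input is an output of a regular merger of index $r$. By Lemma \ref{lem:regular} this input lies in $\sC_r$. Thus essentially all captures are regular, and \eqref{eq:irregular} is proved.

\medskip
\textbf{Step 4: Counting regular collisions.}

We test \eqref{eq:balance} with the indicator functions of $\sA_k$ and $\sC_k$. Only collisions of level at least $k-1$ contribute. By Lemma \ref{lem:regular} and \eqref{eq:irregular},
\begin{equation}\label{eq:masses}
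\begin{aligned}
\int_{\T\times\sA_k}f_t&=\scc_{k-1}(t)-2\sm_k(t)+O(k^{-20}2^{-k})\;,\\
\int_{\T\times\sC_k}f_t&=\sm_k(t)-\scc_k(t)+O(k^{-20}2^{-k})\;.
\end{aligned}
\end{equation}
The left-hand sides are non-negative. By induction, $2^{k+1}\sm_k$ and $2^{k+1}\scc_k$ are at most $1+C\sum_{j\ge k_0}j^{-20}\le2$. A regular collision of index $k$ has level $k$ or $k+1$. Together with \eqref{eq:irregular}, this gives \eqref{eq:improved}.
\end{proof}

\subsection{Passing to the limit}

We use the following form of velocity averaging \cite{GLPS88,GSR02}. Suppose that $g^n$ converges weakly in $L^1((0,T)\times\T\times\R^3)$ and that $(\partial_t+u\partial_y)g^n$ is bounded in $L^1$. Then $\int g^n\phi\dd v$ converges strongly in $L^1((0,T)\times\T)$ for every bounded continuous $\phi(v)$.

\begin{theorem}\label{thm:exist}
Let $\kappa_n\rightharpoonup\delta_0$ be bounded, even probability densities, and let $f^n$ be the solutions of \eqref{FBE} given by Lemma \ref{lem:fuzzy}. Then $(f^n)$ is weakly relatively compact in $L^1$. Every limit point $f$ is a symmetric weak solution of \eqref{BE}. It satisfies \eqref{eq:boot} for $t=T$, and
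\[
\sE(f_t)\le\sE(f_0)\;,\qquad\cH(f_t)+\int_0^t\cD(f_s)\dd s\le\cH(f_0)\qquad\forall t\in[0,T]\;.
\]
\end{theorem}

\begin{proof}
{\it Uniform bound.} Let $\Gamma^n_t$ be the collision measure of $f^n$, and put
\[
\Theta(t)=\sup_{\ell\ge k_0-1}\ell^{-1}2^\ell\,\Gamma^n_t(\Omega_\ell)\;.
\]
Since $\kappa_n$ and $\bar B$ are bounded and $f^n$ has constant energy, the function $t\mapsto\int(|v|^2+|v_*|^2)\dd\Gamma^n_t$ is Lipschitz. Hence $\Theta$ is continuous, and $\Theta(0)=0$. By Proposition \ref{prop:count}, $\Theta(t)\le1$ implies $\Theta(t)\le1/2$. So \eqref{eq:boot} holds for $\Gamma^n_T$. In particular, $Q^\pm_{\kappa_n}(f^n)$ is bounded in $L^1$.

{\it Compactness.} The rest of the proof adapts the scheme of \cite{DL89,DL91}. The bounds on mass, energy and entropy give weak compactness. Along a subsequence we have $f^n\rightharpoonup f$ and $f^n_L:=\min(f^n,L)\rightharpoonup f_L$ for all $L\in\mathbb N$. By equi-integrability, $f_L\uparrow f$. The limit $f$ is symmetric. For almost every $t$ it has the mass of $f_0$ and at most its energy.

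Velocity averaging applies to $f^n$ and to $f^n_L$. It shows that the collision frequencies $\nu^n$ converge to $\nu=\bar B*_vf$ in $L^1_{\rm loc}$. Testing with tensor products, it also shows that
\begin{equation}\label{eq:product}
f^n_L(v)\,(\kappa_n*f^n_L)(v_*)\rightharpoonup f_L(v)f_L(v_*)\qquad\text{weakly* in }L^\infty\;.
\end{equation}
Integrate \eqref{eq:product} against $B\mathbf 1_{\Omega_\ell}$ and let $L\to\infty$. This gives \eqref{eq:boot} for $f$, and hence $Q^\pm(f)\in L^1$.

{\it The equation.} As $\bar B$ is integrable, we have $Q^+_{\kappa_n}(f^n_K)\le CK^2$. Therefore
\[
(\partial_t+u\partial_y)f^n_L=\mathbf 1_{\{f^n<L\}}Q_{\kappa_n}(f^n)\ge Q^+_{\kappa_n}(f^n_K)-CK^2\mathbf 1_{\{f^n\ge L\}}-\nu^nf^n_L\;.
\]
The set $\{f^n\ge L\}$ has measure at most $T/L$. We test with $0\le\phi\in C^1_c([0,T)\times\T\times\R^3)$ and let $n$, $L$ and $K$ tend to infinity in this order. Using \eqref{eq:product}, we obtain
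\[
-\int f(\partial_t+u\partial_y)\phi-\int f_0\phi(0)-\int Q(f)\phi\ge0\;.
\]
So the left-hand side is the integral of $\phi$ against a non-negative measure. Let $\phi$ increase to a function of $t$ alone. Since $f$ conserves mass and $\int Q(f)\dd v=0$, this measure vanishes. Thus $f$ solves \eqref{BE} in distributions with an integrable right-hand side. It therefore has a representative in $C([0,T];L^1)$, and the energy inequality holds for every $t$ by Fatou's lemma.

{\it Entropy inequality.} The function $J(r,s)=(r-s)\log(r/s)$ is non-negative, convex and $1$-homogeneous. Let $\rho^n=\int f^n\dd v$, $\rho=\int f\dd v$ and $\lambda>0$, and put
\[
\Pi^n=\frac{f^n(v)\,(\kappa_n*f^n)(v_*)}{1+\lambda\,\kappa_n*\rho^n}\;.
\]
By Jensen's inequality, the fuzzy entropy dissipation of $f^n$ is at least $\frac14\int J(\Pi^n,(\Pi^n)')B$. The functions $\Pi^n$ are bounded in $L^1$. By velocity averaging they converge to $ff_*/(1+\lambda\rho)$ weakly* as measures. Convex $1$-homogeneous integral functionals are lower semicontinuous under this convergence \cite[Thm.~3.4.3]{But89}, and $\cH$ is weakly lower semicontinuous on sets of bounded mass and energy.

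We integrate the entropy inequality for $f^n$ against a non-negative function of $t$. Letting $n\to\infty$ and then $\lambda\to0$ gives the entropy inequality for almost every $t$. It extends to all $t$ by the continuity of $f$ and the lower semicontinuity of $\cH$.
\end{proof}

\section{Loss of energy}\label{sec:loss}

In this section, $f$ is any symmetric weak solution of \eqref{BE} that satisfies \eqref{eq:boot} for $t=T$. Birth densities are taken up to time $T$. So far we have only bounded the numbers of collisions from above. We now show that the regular collisions do take place, and at the intended times.

\subsection{Persistence of the walls}

Let $F_k$ be the part of $f$ with datum $F_k^0$ and no source. It consists of the particles of the wall $k$ that have not yet collided.

\begin{lemma}\label{lem:wall}
For all $k\ge k_0$ and $t\in[0,T]$,
\[
e^{-1}F_k^0(y-ut,v)\le F_k(t,y,v)\le F_k^0(y-ut,v)\;.
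\]
\end{lemma}

\begin{proof}
By \eqref{eq:line}, it suffices to show that
\[
\int\frac{\bar B(v-v_*)}{|u-u_*|}N(v_*)\dd v_*\le1\qquad\text{for }v\in\sF_k\;.
\]
Consider the terms of index $j$ in $\bar B$. For them $|v_*|$ is close to $V_{j+1}$, and by \eqref{eq:improved} the births at such speeds have mass at most $C2^{-j}$. By \eqref{eq:table}, splittings and exchanges contribute at most $Cj^72^{-j}$.

For mergers, the factor in \eqref{eq:table} is $j^{10}2^j$. By \eqref{eq:irregular}, births from irregular collisions contribute at most $Cj^{-10}$. All other relevant births lie in $\sA_{j+1}$, or in $\sC_n\cup\sD_n$ with $n\ge j$. Those with $n\ge2j$ contribute at most $Cj^{10}2^{-j}$. The rest contribute nothing, because they violate \eqref{eq:supp-psi}:
\begin{itemize}
\item if $v_*\in\sC_n\cup\sD_n$ with $n<2j$, then $|u-u_*|\ge a_n/2>5\eta_j$;
\item if $v_*\in\sA_{j+1}$ and $k\ne j+1$, then $|u-u_*|\ge U_{j+1}/2>5\eta_j$;
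\item if $v_*\in\sA_{j+1}$ and $k=j+1$, then $|u-u_*|\le3\eta_{j+1}<j^{-5}\eta_j$.
\end{itemize}
Summing over $j\ge k_0$ gives the claim.
\end{proof}

\subsection{The cascade}

Put $t_k^\pm=t_k\pm k^{-3}$, so that $t_k^--t_{k-1}^+\ge k^{-2}/2$. We write $o_k$ for any quantity bounded in absolute value by $Ck^{-2}2^{-k}$.

\begin{proposition}\label{prop:cascade}
For all $k>k_0$ we have
\begin{gather}
\sm_k(t_{k-1}^-)+\scc_k(t_{k-1}^-)=o_k\;,\label{eq:early}\\
\sm_k(T)-\sm_k(1)+\scc_k(T)-\scc_k(1)=o_k\;,\label{eq:late}\\
2^{k+1}\sm_k(T)=1+O(1/k_0)\;.\label{eq:flux}
\end{gather}
\end{proposition}

\begin{proof}
\textbf{Step 1: Localisation.}

For $k>k_0$, let $g_k$ be the part of $f$ with datum $0$ and source
\[
q_k(v)=\int B^{\rm ex}_{k-1}\,(f\mathbf 1_{\sC_{k-1}})(v')\,F_k(v_*')\dd v_*\dd\sigma\;.
\]
It consists of the particles captured by $F_k$. Let $g_{k_0}$ be the part with datum $G^0$ and no source. Then $g_k$ has velocities in $\sA_k$. Both $g_k$ and $F_k$ vanish outside
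\[
Z_k=\big\{(t,y):|y-y_k(t)|\le3T\eta_k\big\}\;.
\]

We first count the regular captures of index $k$ whose slow input comes from $f\mathbf 1_{\sF_{k+1}}-F_{k+1}$. By \eqref{eq:bilinear}, and \eqref{eq:interval} with $\ell=k$, their number is at most
\begin{equation}\label{eq:not-fresh}
2k^7N(\sC_k)\,N^{(k)}(\sF_{k+1})\le Ck^82^{-k-\sqrt k}=o_k\;.
\end{equation}
Using this with $k-1$ in place of $k$, together with \eqref{eq:irregular}, we see that the births of the part $f\mathbf 1_{\sA_k}-g_k$ have mass $o_k$. By \eqref{eq:death}, only $o_k$ regular mergers of index $k$ take place outside $Z_k$.

Let $h_k$ be the part of $f$ whose source is the production of velocities in $\sC_k$ by regular mergers inside $Z_k$. Then the births of $f\mathbf 1_{\sC_k}-h_k$ have mass $o_k$. Moreover, $h_k$ vanishes unless $|y-y_k(t)|\le5Ta_k$. We have
\[
y_k(t)-y_{k+1}(t)=\Delta_k(t-t_k)\;,
\]
and $\Delta_kk^{-3}$ is much larger than $Ta_k$, while $T\Delta_k$ is small. Hence the spatial supports of $h_k$ and $F_{k+1}$ meet only for $t\in[t_k^-,t_k^+]$, and during this interval they pass completely through each other. By \eqref{eq:death} and \eqref{eq:not-fresh},
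\begin{equation}\label{eq:capture-time}
\scc_k(t_k^-)+\scc_k(T)-\scc_k(t_k^+)=o_k\qquad\forall k\ge k_0\;.
\end{equation}

\medskip
\textbf{Step 2: The beams merge.}

We first show that
\begin{equation}\label{eq:sup}
\int_\C g_k(t,y,u,p)\dd p\le Ck2^{-k}\eta_k^{-2}\;.
\end{equation}
For $k=k_0$ this is clear. For $k>k_0$, the spatial density of $F_k$ is at most $k^{-6}/(2\eta_k)$. So the definition of $B^{\rm ex}_{k-1}$ gives
\[
\int_\C q_k\dd p\le\frac{2\beta_{k-1}}{\eta_k}\cdot\frac{k^{-6}}{2\eta_k}\int_{\sC_{k-1}}f\dd v\;.
\]
We integrate this along a characteristic with $|u-U_k|\le2\eta_k$. By \eqref{eq:line}, the last factor contributes at most $2N(\sC_{k-1})/U_{k-1}\le C2^{-k}/U_{k-1}$. This proves \eqref{eq:sup}.

For $t\ge t_{k-1}^+$, let $g\le g_k$ be obtained by switching off the source of $g_k$ at time $t_{k-1}^+$. Put $\bar g=\int g\dd p$ and $\mu(t)=\int g_t$. By symmetry, each of the four discs carries a quarter of $\bar g$. So Lemma \ref{lem:regular} gives
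\[
\nu(t,y,v)\ge\frac{\alpha_k}2\int_{|u-u_*|\ge2k^{-5}\eta_k}\bar g(t,y,u_*)\dd u_*\qquad\text{for }v\in\sA_k\;.
\]
The spatial support of $g_t$ has length at most $6T\eta_k$. By the Cauchy--Schwarz inequality and \eqref{eq:sup},
\begin{align*}
-\dot\mu=\int\nu g&\ge\frac{\alpha_k}2\Big(\int_\T\Big(\int\bar g\dd u\Big)^2\dd y-4k^{-5}\eta_k\|\bar g\|_\infty\,\mu\Big)\\
&\ge\frac{k^52^k}2\Big(\frac{\mu^2}{6T}-Ck^{-4}2^{-k}\mu\Big)\;.
\end{align*}
As long as $\mu\ge k^{-2}2^{-k}$, this yields $\frac{\mathrm d}{\mathrm dt}(1/\mu)\ge k^52^k/(24T)$. That cannot last for a time $k^{-2}/2$. Since $\mu$ is non-increasing, we have $\mu(t)\le k^{-2}2^{-k}$ for $t\ge t_k^-$.

By Step 1, the births of $f\mathbf 1_{\sA_k}-g$ have mass $o_k$. Thus $f_t$ has mass $o_k$ in $\T\times\sA_k$ for $t\ge t_k^-$. Now \eqref{eq:masses} and \eqref{eq:capture-time} give
\begin{equation}\label{eq:merged}
2\sm_k(t)=\scc_{k-1}(T)+o_k\qquad\forall t\in[t_k^-,T]\;,\ k\ge k_0\;.
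\end{equation}

\medskip
\textbf{Step 3: The fast products are captured.}

Consider a characteristic that starts in the support of $h_k$ at time $t_k^-$. By time $t_k^+$ it has crossed the whole wall $k+1$, at relative normal speeds at most $U_k$. By Lemmas \ref{lem:regular} and \ref{lem:wall}, along this characteristic
\[
\int_{t_k^-}^{t_k^+}\nu\dd t\ge\beta_k\,\frac{(k+1)^{-6}}{e\,U_k}\ge\frac k4\;.
\]
The mass of $h_k$ at time $t_k^-$ is at most $2^{-k}$. By \eqref{eq:merged}, its later births have mass $o_k$. Hence the mass of $f_T$ in $\T\times\sC_k$ is at most $e^{-k/4}2^{-k}+o_k$. So \eqref{eq:masses} gives
\begin{equation}\label{eq:captured}
\scc_k(T)=\sm_k(T)+o_k\;.
\end{equation}

\medskip
\textbf{Step 4: Conclusion.}

By \eqref{eq:merged} and \eqref{eq:captured}, both $2^{k+1}\sm_k(T)$ and $2^{k+1}\scc_k(T)$ equal $2^k\scc_{k-1}(T)+O(k^{-2})$. Since $2^{k_0}\scc_{k_0-1}=1$, this proves \eqref{eq:flux}. Estimate \eqref{eq:late} follows from \eqref{eq:capture-time} and \eqref{eq:merged}, as $t_k^+<1$. Finally, \eqref{eq:early} follows from \eqref{eq:capture-time} and the inequality $2\sm_k(t)\le\scc_{k-1}(t)+o_k$ contained in \eqref{eq:masses}.
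\end{proof}

\subsection{The energy balance}

\begin{theorem}\label{thm:loss}
Let $f$ be a symmetric weak solution of \eqref{BE} satisfying \eqref{eq:boot} for $t=T$. Then $\sE(f_t)$ is constant on $[0,1)$ and on $[1,T]$, and
\[
\sE(f_T)\le\frac C{k_0}\,\sE(f_0)\;.
\]
\end{theorem}

\begin{proof}
By \eqref{eq:irregular}, \eqref{eq:early} and \eqref{eq:late}, the function $|v|^2+|v_*|^2$ is integrable with respect to $\Gamma_t$ for every $t<1$, and with respect to $\Gamma_T-\Gamma_1$. Test \eqref{eq:balance} with $\min(|v|^2,R)$ and let $R\to\infty$. By dominated convergence, the energy is constant on both intervals.

To compute the jump, let $K>k_0$ and test \eqref{eq:balance} at time $T$ with
\[
\phi_K(v)=|v|^2\,\mathbf 1_{\{|v|^2\le\frac322^K\}}\;.
\]
We have $\overline\nabla\phi_K=0$ for all collisions of level less than $K$, and for all regular collisions of index less than $K$. The remaining collisions contribute as follows.
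\begin{itemize}
\item Irregular collisions contribute $O(K^{-20})$, by \eqref{eq:irregular}.
\item For a regular capture of index $k\ge K$, the function $\phi_K$ vanishes at both fast velocities, so $|\overline\nabla\phi_K|\le C$. These collisions contribute $O(2^{-K})$.
\item For a regular merger of index $k>K$, only the output in $\sD_k$ can contribute. Its speed is at most $4\delta V_k$, and $\phi_K(v)\le2V_K|v|$. These collisions contribute at most $C\delta\sum_{k>K}2^{-k}V_kV_K\le C\delta$.
\item For a regular merger of index $K$, only the output in $\sC_K$ is cut off. Hence $\overline\nabla\phi_K\le-(1-\delta)^22^{K+1}$. By \eqref{eq:flux}, these collisions contribute at most $-1+C/k_0$.
\end{itemize}
Letting $K\to\infty$ and using $\delta\le1/k_0$, we obtain
\[
\int|v|^2f_T\le\int|v|^2f_0-1+\frac C{k_0}\;.
\]
The claim now follows from \eqref{eq:E0}.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:main}]
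Take $B$ and $f_0$ from \eqref{eq:B} and \eqref{eq:datum}, with $k_0$ so large that $C/k_0\le\varepsilon$ in Theorem \ref{thm:loss}. Theorems \ref{thm:exist} and \ref{thm:loss} give the compactness, the equation, (ii) and (iii).

By \eqref{eq:boot}, we have $\sum_\ell2^{q\ell/2}\Gamma_T(\Omega_\ell)<\infty$ for $q<2$. Hence $|v|^qQ^\pm(f)\in L^1$. Since the energy is bounded, we may test the equation with $\phi(t,x)$ and $v\,\phi(t,x)$. This gives the local conservation laws for mass and momentum.

Finally, if $f$ solves \eqref{BE} or \eqref{FBE} with the kernel $B$, then $\lambda f$ solves it with the kernel $B/\lambda$. The choice $\lambda=\|f_0\|_{L^1}^{-1}\ge1$ turns the datum into a probability density and preserves all other assertions.
\end{proof}

\begin{remark}
The continuity argument in the proof of Theorem \ref{thm:exist} applies to every weak solution with $|v|^2Q^\pm(f)\in L^1([0,T]\times\T\times\R^3)$. Such a solution would conserve energy. By Theorem \ref{thm:loss}, equation \eqref{BE} therefore has no symmetric weak solution in this class, whatever approximation is used to construct it.
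\end{remark}

\appendix

\section{Solvability of the fuzzy equation}

Our kernel does not satisfy the assumptions of \cite{EH24}, so we indicate the argument. It follows \cite{Ark72} and \cite[Sec.~3]{EH24}. Let $\cD_\kappa$ be defined like $\cD$, with $f_*$ and $f_*'$ evaluated at $x_*$ and with an additional integration against $\kappa(x-x_*)\dd x_*$.

\begin{lemma}\label{lem:fuzzy}
Let $B$ and $f_0$ be given by \eqref{eq:B} and \eqref{eq:datum}, and let $\kappa$ be a bounded, even probability density on $\T^3$. Then \eqref{FBE} has a unique solution $f\in C([0,T];L^1)$. It is non-negative and symmetric, depends only on $(t,y,v)$, and conserves mass and energy. Moreover,
\[
\cH(f_t)+\int_0^t\cD_\kappa(f_s)\dd s\le\cH(f_0)\qquad\forall t\in[0,T]\;.
\]
\end{lemma}

\begin{proof}
The bilinear maps associated with $Q_\kappa^\pm$ are bounded on $L^1$, with norm at most $\|\kappa\|_\infty\|\bar B\|_\infty$. The same holds with the weight $1+|v|^2$. The contraction principle along characteristics gives a unique local solution. It is non-negative because the collision frequency is bounded. It conserves mass and energy, and is therefore global. By uniqueness it inherits the invariances of $B$ and $f_0$.

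For the entropy inequality, let $B^L$ be the sum of the terms of index at most $L$ in \eqref{eq:B}. Let $f^L$ be the solution with kernel $B^L$ and datum $\min(f_0,L)+L^{-1}e^{-|v|^2}$. On the support of $B$ we have $\sigma\cdot z/|z|\ge-1/2$. There, for fixed $v$ and $\sigma$, the map $v_*\mapsto v_*'$ is injective with Jacobian $(1+\sigma\cdot z/|z|)/8\ge1/16$. Hence
\[
\|Q_\kappa^+(f^L)\|_\infty\le C\|B^L\|_\infty\|\kappa\|_\infty\|f^L\|_{L^1}\|f^L\|_\infty\;.
\]
So $f^L$ is bounded on $[0,T]$. Since the collision frequency is bounded, $f^L$ is also bounded below by a multiple of $e^{-|v|^2}$. Thus $|\log f^L|$ grows at most quadratically in $v$, and multiplying the equation by $1+\log f^L$ gives the entropy identity for $f^L$.

As $\|\bar B-\bar B^L\|_\infty\to0$, Gronwall's lemma shows that $f^L\to f$ in $C([0,T];L^1)$. The initial entropies converge and the energies stay bounded. The inequality follows from the lower semicontinuity of $\cH$ and Fatou's lemma.
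\end{proof}

\end{document}
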